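\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\II{\mathbb{I}}
\def\RP{\mathbb{R}\mathrm{P}}
\def\rk{\operatorname{rk}}
\def\sd{\operatorname{sd}}
\def\fib{\operatorname{fib}}
\def\Si{\Sigma^\infty}
\def\Om{\Omega^\infty}
\def\cC{\mathcal{C}}
\def\cJ{\mathcal{J}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}

\begin{document}

\title[The Adams filtration of cohomotopy groups]{A geometric description of the Adams filtration of cohomotopy groups}
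\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{cohomotopy, Adams filtration, rank of the derivative, Lipschitz maps, Goodwillie calculus}
\subjclass{55Q55, 55Q45, 55T15, 58K05}

\begin{abstract}
We study the least rank of the derivative of a Lipschitz map in a given homotopy class of maps from a closed $(n+k)$-dimensional manifold to the $n$-sphere.
We prove that a class of Adams filtration exactly $s$ requires rank at least $\lfloor n/(s+1)\rfloor$.
If the order of the class is prime to $s!$, we construct a representative that attains this bound up to a constant depending only on $k$.
Hence, away from small primes, the rank measures the Adams filtration in every co-degree.
The class $\eta^2$ shows that the condition on the order cannot be dropped.
As an application, we find classes that have representatives of arbitrarily small $j$-dilation but none of rank less than $j$.
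\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed smooth manifold of dimension $n+k$.
For $n\geq k+2$, the cohomotopy set $\pi^n(X)=[X,S^n]$ is an abelian group, and pulling back the generator of $H^n(S^n;\ZZ)$ gives an exact sequence
\begin{equation}\label{eq:ses}
0\longrightarrow F^1\pi^n(X)\longrightarrow \pi^n(X)\longrightarrow H^n(X;\ZZ).
\end{equation}
The kernel is the first term of the \emph{Adams filtration} $\pi^n(X)\supset F^1\supset F^2\supset\cdots$, which ends with $F^{k+1}=0$.
In co-degree $k=1$, the sequence~\eqref{eq:ses} is well understood geometrically.
Following Kirby, Melvin and Teichner~\cite{KMT} and Konstantis~\cite{Ko}, Jung and Rot~\cite{JR} computed it for all closed manifolds by means of framed links.
They show that $F^1$ is either zero or $\ZZ_2$, according to a division of manifolds into two types.
In higher co-degree the filtration has more steps, and one would like to know what they mean for an actual map $X\to S^n$.

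The Pontryagin--Thom construction starts from a regular value.
A smooth essential map to $S^n$ has rank $n$ somewhere by Sard's theorem, but this fails with less regularity.
Building on an example of Kaufman~\cite{Ka}, Wenger and Young~\cite{WY} found essential Lipschitz maps between spheres whose derivative has non-maximal rank almost everywhere.
Goldstein, Haj{\l}asz and Pankka~\cite{GHP} found such $C^1$ maps $S^{n+1}\to S^n$ for $n\geq4$.
Guth~\cite[\S13]{Gu} posed the general problem of relating the rank of a map to its homotopy class.
Lower bounds for the rank follow from the dilation inequalities in~\cite{Gu}, which apply to classes detected by the Hopf invariant or by a Steenrod square.

In this article, we show that the rank is governed by the Adams filtration.
For $x\in\pi^n(X)$, let $\rk(x)$ be the least integer $r$ such that $x$ contains a Lipschitz map whose derivative has rank at most $r$ almost everywhere.
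Our first result holds at all primes.

\begin{theorem}\label{thm:lower}
Let $x\in\pi^n(X)$ and $w\geq 1$.
If $w\cdot(\rk(x)+1)\leq n$, then $x\in F^w\pi^n(X)$.
In particular, $\rk(x)\geq\lfloor n/(k+1)\rfloor$ whenever $x\neq0$.
\end{theorem}

The main theorem is a converse.
Note that every element of $F^1$ has finite order.

\begin{theorem}\label{thm:main}
For every $k$ there is a constant $C=C(k)$ with the following property.
Let $X$ be a closed manifold of dimension $n+k$, where $n\geq k+2$.
Suppose that $s\geq1$ and that $x\in F^s\pi^n(X)$ has order prime to $s!$.
Then $\rk(x)\leq n/(s+1)+C$.
Consequently, if $x\notin F^{s+1}\pi^n(X)$, then
\[
\Big\lfloor \frac{n}{s+1}\Big\rfloor\ \leq\ \rk(x)\ \leq\ \frac{n}{s+1}+C .
\]
\end{theorem}

The theorem applies to all classes of filtration one, and to all $p$-primary classes of filtration less than $p$.
The latter include all $p$-primary classes in $F^1$ when $k<p(2p-3)$.
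For smaller primes, the formula is false in general.

\begin{theorem}\label{thm:etasq}
The class $\eta^2\in\pi_{n+2}(S^n)$ has filtration two, but $\rk(\eta^2)=n/2+O(1)$.
\end{theorem}

We do not determine the rank of a general $p$-primary class of filtration $s\geq p$.
Also, the maps that we construct are Lipschitz, and we make no claim that they are $C^1$.

The proof of Theorem~\ref{thm:lower} is a variant of the classical cup-length argument.
The analytic step in the proof of Theorem~\ref{thm:main} is the self-similar extension of Kaufman and of Wenger and Young.
The main work is to build a cell complex to which this extension can be applied in all dimensions at once.
For this we use Goodwillie's calculus~\cite{Go2,Go3}.
The construction is guided by the principle that, away from small primes and in a range, a space is the same as a cocommutative coalgebra in spectra (see Heuts~\cite{He}), although we do not use that result.

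We collect background in Section~\ref{sec:prelim} and prove Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.
Section~\ref{sec:systems} introduces self-similar systems and shows how they give rise to maps of small rank.
In Section~\ref{sec:divided} we construct such systems from divided powers, and in Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main}.
Section~\ref{sec:two} contains the proof of Theorem~\ref{thm:etasq}.
We close with applications in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a closed smooth manifold of dimension $n+k$ with $n\geq k+2$, so that $\pi^n(X)=[\Si_+X,\Sigma^n\Sph]$.
Diagrams, limits and colimits of spaces and spectra are understood in the homotopy coherent sense.

\subsection*{Maps of small rank}

A Lipschitz map on a manifold or a simplex has \emph{rank at most $r$} if its derivative has rank at most $r$ almost everywhere.
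The following fact is well known.

\begin{lemma}\label{lem:rank}
If $f$ has rank at most $r$ and $g$ is a Lipschitz map from a simplex to the domain of $f$, then $f\circ g$ has rank at most $r$.
\end{lemma}

\begin{proof}
The claim is local, so we work in charts.
Let $\omega$ be a smooth $(r+1)$-form on the target.
For a Lipschitz $(r+1)$-simplex $\gamma$, the integral $\int (f\circ\gamma)^*\omega$ is continuous under uniform convergence of $\gamma$ with bounded Lipschitz constants, by weak continuity of minors.
By Fubini's theorem, it vanishes for almost every translate of an affine simplex in the interior of the domain.
By approximation it therefore vanishes for all affine $\gamma$, and then for all Lipschitz $\gamma$.
Apply this to the restrictions of $g$ to affine $(r+1)$-simplices and differentiate.
\end{proof}

For a compact polyhedron $K$ and fixed $r$, let $R(K)$ be the simplicial set of Lipschitz maps $\Delta^q\to K$ of rank at most $r$.
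By Lemma~\ref{lem:rank}, this is a Kan complex, and it comes with an evaluation map $R(K)\to K$.
A map from a compact polyhedron $P$ to $R(K)$ is represented by a map $P\to K$ that is Lipschitz of rank at most $r$ on each simplex.
The same holds relative to a subpolyhedron.
Conversely, such a map $P\to K$ determines a map $P\to R(K)$, independently of the triangulation.
Finally, the Lipschitz singular complex of the $r$-skeleton $K^{(r)}$ lies in $R(K)$, which gives a natural map $K^{(r)}\to R(K)$.

\subsection*{The Adams filtration}

Let $\II$ be the fiber of the unit $\Sph\to H\ZZ$.
We define
\[
F^s\pi^n(X)=\operatorname{im}\big([\Si_+X,\Sigma^n\II^{\wedge s}]\to[\Si_+X,\Sigma^n\Sph]\big).
\]
The spectrum $\II$ has finite homotopy groups, so it is the wedge of its localizations $\II_{(p)}$.
Each $\II_{(p)}$ is $(2p-3)$-connective, meaning that its homotopy vanishes below degree $2p-3$.
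Hence $F^1$ is finite and $F^{k+1}=0$, and the $p$-part of $F^s$ vanishes if $s(2p-3)>k$.
For $X=S^{n+k}$ with $k>0$, this is the classical Adams filtration at each prime.

\subsection*{Connectivity estimates}

We use three standard results.
In the first two, $A$ is an $(r-1)$-connected space and $a\geq r\geq2$.
\begin{enumerate}[(C1)]
\item \emph{Blakers--Massey and Freudenthal.}
If $A\to G$ is $a$-connected, then the maps
\[
A\to\fib\big(G\to\Om\Si(G/A)\big),\qquad \fib(A\to G)\to\Omega\Om\Si(G/A)
\]
are $(a+r-2)$-connected.
\item \emph{Ganea and Freudenthal.}
If $A\to G\to\Om B$ is a fiber sequence and $B$ is $(a+1)$-connective, then $\Si(G/A)\to B$ is $(a+r-2)$-connected.
\item \emph{Goodwillie~\cite{Go2,Go3} and Johnson~\cite{Jo}.}
A simply connected pointed space $Y$ is the limit of a natural tower of fibrations with layers
\[
\Om\big(\partial_t\wedge(\Si Y)^{\wedge t}\big)_{h\Sigma_t},\qquad t\geq1,
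\]
where $\partial_t$ is a wedge of $(1-t)$-spheres.
The connectivity of the map from $Y$ to the $t$-th stage tends to infinity with $t$.
\end{enumerate}
We also use that $u$-excisive functors to spectra are closed under extensions and homotopy orbits.
The smash product of a $u$-excisive and a $v$-excisive functor is $(u+v)$-excisive~\cite{Go2}.

\section{The lower bound}\label{sec:lower}

Near a point of $S^n$, the identity is a product of $w$ coordinate projections.
We show that a map of small rank pulls each factor back to a class of positive filtration.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $f\colon X\to S^n$ have rank at most $r$, and write $n=n_1+\dots+n_w$ with all $n_i>r$.
Identify $S^n$ with the one-point compactification of $\prod\RR^{n_i}$.
Let $q_i\colon\RR^{n_i}\to S^{n_i}$ collapse the complement of the open unit ball.
Then $q=q_1\wedge\dots\wedge q_w$ defines a self-map of $S^n$ homotopic to the identity.

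Choose a smooth triangulation of $X$.
Let $P$ be the union of the closed simplices whose image meets the product of the closed balls of radius $2$.
If the triangulation is fine enough, then $f(P)\subset\RR^n$ and each simplex of $P$ has an image of diameter less than $1$.
Write $f|_P=(f_1,\dots,f_w)$, and let $A_i\subset P$ be the union of the simplices on which $|f_i|\geq1$.
If a simplex of $P$ is a face of a simplex outside $P$, then some $|f_i|$ exceeds $2$ at a point of it, so it lies in $A_i$.
Therefore $q\circ f$ factors as
\begin{equation}\label{eq:product}
X_+\longrightarrow P\big/\textstyle\bigcup A_i\longrightarrow (P/A_1)\wedge\dots\wedge(P/A_w)\xrightarrow{\ g_1\wedge\dots\wedge g_w\ }S^n,
\end{equation}
where the middle map is the diagonal and $g_i=q_i\circ f_i$.

By Lemma~\ref{lem:rank} and the area formula, $f_i$ maps the $n_i$-skeleton of $P$ to a null set of $\RR^{n_i}$.
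So $g_i$ is null-homotopic on the $n_i$-skeleton of $P/A_i$, and it pulls back the generator of $H^{n_i}(S^{n_i};\ZZ)$ to zero.
This means that $g_i$ lifts stably to $\Sigma^{n_i}\II$.
Inserting these lifts into~\eqref{eq:product} lifts $f$ to $\Sigma^n\II^{\wedge w}$.
The last statement of the theorem follows from $F^{k+1}=0$.
\end{proof}

\section{Self-similar systems}\label{sec:systems}

Fix $n$ and $r\geq3$, and choose an integer $L$ with $(L-1)^{a+1}\geq L^a$ for all $a\leq n+1$.
Let $\cC$ be the category whose objects are the cubes $K=[0,L^\nu]^a$ with $\nu\geq 0$ and $a\leq n+1$, divided into unit cubes.
Its morphisms are the embeddings of cubical complexes obtained by translating and by inserting constant coordinates.
We write $\square^a=[0,1]^a$, so $\cC(\square^a,K)$ is the set of $a$-cubes of $K$.
Scaling by $L$ is a functor $\sd\colon\cC\to\cC$, which we think of as subdivision.

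A \emph{system} is a functor $F$ from $\cC$ to spaces or spectra with a natural transformation $\sigma\colon F\to F\circ\sd$.
A map of systems is a natural transformation together with a natural homotopy making it commute with $\sigma$.
Limits, colimits and connectivity are taken objectwise.
The skeleta $K\mapsto K^{(a)}$ and the functor $K\mapsto R(K)$ are systems, with $\sigma$ given by scaling.
We write $K_0$ for the system $K\mapsto K^{(r)}$.
It is $(r-1)$-connected and maps to $R$.

A \emph{cell of type $a$ and dimension $q$} is a copy of $\cC(\square^a,-)\times D^q$ attached to the underlying functor of a system.
Thus it contributes one $q$-cell for each $a$-cube of $K$.
We also consider diagrams of systems indexed by a finite poset $\cJ$.
In that case a cell is a copy of $\cC(\square^a,-)\times\cJ(j,-)\times D^q$.

\begin{lemma}\label{lem:cells}
Let $A\to F$ be a map of $\cJ$-diagrams of systems of simply connected spaces.
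Let $B$ be a $\cJ$-diagram of systems of spectra with finitely many cells, all of dimensions between $3$ and $N-1$.
Suppose we are given an $N$-connected map $\Si(F/A)\to B$.
Then $A\to F$ factors through a diagram of systems $A'$, obtained from $A$ by attaching one cell for each cell of $B$, such that $\Si(A'/A)\to B$ is an equivalence.
The same holds for $p$-local spaces, spectra and cells.
\end{lemma}

\begin{proof}
We first ignore $\sigma$.
Suppose that the cells of dimension less than $q$ have been attached, so that $\Si(A'/A)$ is identified with the skeleton $B^{(q-1)}$ over $B$.
Then $A'\to F$ is objectwise $(q-1)$-connected.
For $q<N$, the Hurewicz theorem gives
\[
\pi_q(F,A')\cong H_q(F,A')\cong\pi_q(B,B^{(q-1)})
\]
at each object.
Every $q$-cell of $B$ therefore determines a relative homotopy class, along which we attach a cell to $A'$.

At the end, $\Si(A'/A)\to B$ is an equivalence, and so $A'\to F$ is $(N-1)$-connected.
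Since the new cells have dimension at most $N-1$, the composite $A'\to F\to F\circ\sd$ lifts to $A'\circ\sd$ relative to $A$.
This lift defines $\sigma$ on $A'$ and makes $A'\to F$ a map of systems.
\end{proof}

We call a system of spaces $W$ \emph{thin} if it is obtained from $K_0$ by attaching finitely many cells of dimension at least $3$, subject to two conditions:
\begin{enumerate}[i)]
\item every cell of type $a$ has dimension greater than $a$;
\item $\sigma$ is cellular, and on the cellular chains of $(W,K_0)$ it sends the copy of a cell over an $a$-cube to the sum of its copies over the $L^a$ subcubes.
\end{enumerate}
The first condition leaves enough room for the self-similar construction of~\cite{Ka,WY}.

\begin{prop}\label{prop:thin}
If $W$ is thin, then $K_0\to R$ extends to a map of systems $\rho\colon W\to R$.
\end{prop}

\begin{proof}
Let $W^q$ be the union of $K_0$ and the cells of dimension at most $q$.
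Suppose that $\rho$ is defined on $W^{q-1}$, together with a homotopy $\rho\sigma\simeq\sigma\rho$.
Consider a cell of type $a$ and dimension $q$, with characteristic map $\chi\colon\square^q\to W(\square^a)$.
Represent $\rho\circ\chi|_{\partial\square^q}$ by a Lipschitz map $\theta\colon\partial\square^q\to\square^a$ of rank at most $r$.

For $b=1,\dots,L^a$, let $\iota_b\colon\square^a\to\square^a$ be the homotheties of ratio $1/L$ onto the subcubes.
Since $q>a$, we have $(L-1)^q\geq L^a$.
So there are $L^a$ homotheties $\kappa_b\colon\square^q\to\square^q$ of ratio $1/L$ whose images are disjoint and lie in the interior.
Let $P$ be the complement of the interiors of these images.

The space $W^{q-1}(\sd\square^a)$ is simply connected, so $\pi_q(W^q,W^{q-1})$ is the group of cellular $q$-chains at $\sd\square^a$.
By ii), we can deform $\sigma\circ\chi$ relative to the boundary so that it maps $P$ into $W^{q-1}$ and restricts to the $b$-th copy of $\chi$ on the $b$-th hole.
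We compose with $\rho$ on $P$, insert the homotopy $\rho\sigma\simeq\sigma\rho$ on a collar of $\partial\square^q$, and rescale.
This gives a Lipschitz map $h\colon P\to\square^a$ of rank at most $r$ with
\[
h|_{\partial\square^q}=\theta,\qquad h\circ\kappa_b|_{\partial\square^q}=\iota_b\circ\theta .
\]

Take any Lipschitz extension $u_0\colon\square^q\to\square^a$ of $\theta$.
Define $u_{\nu+1}$ to be $h$ on $P$ and $\iota_b\circ u_\nu\circ\kappa_b^{-1}$ on the $b$-th hole.
The maps $\iota_b$ and $\kappa_b$ have the same ratio, so the Lipschitz constants of the $u_\nu$ are bounded.
The iteration is a contraction in the uniform norm.
Its limit is a Lipschitz map $u$ with
\begin{equation}\label{eq:selfsimilar}
u|_P=h,\qquad u\circ\kappa_b=\iota_b\circ u .
\end{equation}
Outside the holes of the $\nu$-th generation, $u$ consists of rescaled copies of $h$.
These holes have total volume $L^{(a-q)\nu}$, which tends to zero.
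Hence $u$ has rank at most $r$.
We use $u$ to extend $\rho$ over the cell, and~\eqref{eq:selfsimilar} extends the homotopy $\rho\sigma\simeq\sigma\rho$.
\end{proof}

\section{Divided powers}\label{sec:divided}

In this section we fix a prime $p$.
All spectra, including $\Sph$ and suspension spectra, are localized at $p$.
For a spectrum $J$ over $\Sph$ and $w<p$, put
\[
\Gamma^wJ=(J^{\wedge w})^{h\Sigma_w}.
\]
This is a retract of $J^{\wedge w}$ and a $w$-excisive functor of $J$.
Applying $J\to\Sph$ to the last factor gives maps $\Gamma^wJ\to\Gamma^{w-1}J\to\dots\to\Gamma^0J=\Sph$.

Let $\cQ(J)$ be the space of sections of $J\to\Sph$.
Since $\Gamma^w\Sph=\Sph$, functoriality gives compatible maps $\Si_+\cQ(J)\to\Gamma^wJ$.

\begin{lemma}\label{lem:sections}
If the fiber of $J\to\Sph$ is $m$-connective with $m\geq1$, then $\Si_+\cQ(J)\to\Gamma^wJ$ is $((w+1)m-1)$-connected.
\end{lemma}

\begin{proof}
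Write $J=\Sph\vee A$.
The map becomes $\Si_+\Om A\to\bigvee_{t\leq w}(A^{\wedge t})^{h\Sigma_t}$, and its $t$-th component is the $t$-fold diagonal followed by the counits.
The Taylor tower of $\Si_+\Om A$ has layers $(A^{\wedge t})_{h\Sigma_t}$.
The map to its $w$-th stage is $((w+1)m-1)$-connected~\cite{AK}.
On the $t$-th layer our map is the norm, because the multilinear part of $(a_1+\dots+a_t)^{\otimes t}$ is the sum over all permutations.
For $t<p$ the norm is an equivalence.
\end{proof}

Now let $\Delta\geq1$ be an integer with $r\geq2\Delta$, and put
\[
a_w=w(r-\Delta)+\Delta,\qquad K_w=K^{(a_{w+1})},\qquad B_w=K_w/K_{w-1}.
\]
Then $a_1=r$, in agreement with our earlier notation $K_0$, and
\begin{equation}\label{eq:gap}
a_u+a_v=a_{u+v}+\Delta .
\end{equation}
The system $B_w$ has one cell of type $a$ and dimension $a$ for each $a\leq n+1$ with $a_w<a\leq a_{w+1}$.

We define systems of spectra by $E_0(J)=\Si_+K_0$ and the pushouts
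\[
E_w(J)=E_{w-1}(J)\ \cup_{\,\Gamma^wJ\wedge (K_{w-1})_+}\ \Gamma^wJ\wedge (K_w)_+ .
\]
The gluing map factors through $\Gamma^{w-1}J\wedge(K_{w-1})_+$.
Thus $E_w/E_{w-1}=\Gamma^wJ\wedge B_w$, the functor $E_w$ is $w$-excisive, and $E_w(J)$ maps to $\Si_+K\simeq\Sph$.

We want to show that $E_w(J)$ is the suspension spectrum of a system of spaces.
The induction needs a stronger statement.
A \emph{datum} consists of a finite poset $\cJ$, a $\cJ$-diagram $J$ of finite connective spectra over $\Sph$, and a $\cJ$-diagram $Q$ of finite complexes with a map $Q\to\cQ(J)$.

\begin{prop}\label{prop:desuspend}
Let $w<p$, and let $(J,Q)$ be a datum.
There is a number $\Delta_0$, depending only on $p$, $w$ and the datum, such that the following holds for $\Delta\geq\Delta_0$ and $r\geq2\Delta$.
There are a $\cJ$-diagram $Y$ of systems of simply connected $p$-local spaces, maps $K_0\to Y$ and $Q\times K_w\to Y$, and an equivalence
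\[
\Si_+Y\simeq E_w(J)
\]
over $\Sph$.
It identifies these two maps, over $\Sph$, with $E_0\to E_w(J)$ and with the composite $\Si_+(Q\times K_w)\to\Gamma^wJ\wedge(K_w)_+\to E_w(J)$.
\end{prop}

Such a $Y$ is automatically $(r-1)$-connected.

\begin{proof}
For $w=0$, take the localization of $K_0$ and the projection $Q\times K_0\to K_0$.
Suppose that $w\geq1$ and that the statement holds for $w-1$ and all data.
Below, $c$ denotes various constants that depend only on $p$, $w$ and $(J,Q)$.

\smallskip
\emph{Step 1: A larger datum.}
Let $\cP$ be the poset of subsets of $\{0,\dots,w\}$.
For $U\in\cP$, let $J*U$ be the fiberwise join of $J$ and $U$ over $\Sph$.
The cube $U\mapsto J*U$ is strongly cocartesian, and $J*\varnothing=J$.
Its terms are finite and connective.
For $U\neq\varnothing$, the fiber of $J*U\to\Sph$ is a wedge of suspensions of the fiber of $J\to\Sph$.

For an integer $\ell$ to be chosen, let $J'=J*U_1*\dots*U_\ell$, a diagram on $\cJ\times\cP^\ell$.
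We identify $\cJ$ with $\cJ\times\{\varnothing\}^\ell$.
If $D$ is any diagram on $\cJ\times\cP^\ell$, let $TD$ be its limit over $(\cP\setminus\{\varnothing\})^\ell$.
This is Goodwillie's iterated construction from~\cite{Go3}.
It is a diagram on $\cJ$ that receives a map from $D|_\cJ$, and it has two properties:
\begin{itemize}
\item $T$ lowers the connectivity of objects and maps by at most $\ell w$;
\item $\Phi(J)\to T\Phi(J')$ is an equivalence for every $w$-excisive functor $\Phi$.
\end{itemize}

If all $U_i$ are non-empty, the fiber of $J'\to\Sph$ is $(\ell-1)$-connective.
By Lemma~\ref{lem:sections}, the map $T\Si_+\cQ(J')\to T\Gamma^wJ'\simeq\Gamma^wJ$ is therefore $(\ell-w-2)$-connected.
We extend $Q$ constantly to $\cJ\times\cP^\ell$ and then attach finitely many cells at the indices where all $U_i$ are non-empty.
At those indices $\cQ(J')$ is simply connected and of finite $p$-local type, provided that $\ell\geq3$.
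So we can obtain a datum $(J',Q')$ extending $(J,Q)$ for which
\begin{equation}\label{eq:tau}
T\Si_+Q'\longrightarrow\Gamma^wJ
\end{equation}
is also $(\ell-w-2)$-connected.

The cofiber $\Gamma^wJ/\Si_+Q$ is a connective diagram with finitely many cells.
We fix $\ell$ so that $\ell-w-2$ exceeds their dimensions.
Then~\eqref{eq:tau} has a section $\tau$ under $\Si_+Q$.

Apply the induction hypothesis to $(J',Q')$.
We get a diagram $Y'$ with $\Si_+Y'\simeq E_{w-1}(J')$, and we put $Y_0=Y'|_\cJ$.

\smallskip
\emph{Step 2: The map $Y_0\to TY'$ is $(a_{w+1}+\Delta-c)$-connected.}
This is an objectwise claim.
We fix $K$ and use one of its vertices as a base point.
The reduced suspension spectrum of $Y'$ is filtered with quotients
\[
\Si K_0,\qquad \Gamma^uJ'\wedge B_u\quad(1\leq u\leq w-1).
\]
The $u$-th quotient, for $0\leq u\leq w-1$, is a $u$-excisive functor of $J'$ and is $a_{\max(u,1)}$-connective.

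We filter the spectrum $(\partial_t\wedge(\Si Y')^{\wedge t})_{h\Sigma_t}$ in (C3) by the total degree $u_1+\dots+u_t$.
The part of total degree at most $w$ is a $w$-excisive functor of $J'$, so it is unchanged by $T$.
A term of total degree at least $w+1$ can only occur for $t\geq2$.
By~\eqref{eq:gap}, its connectivity is at least
\[
\sum_{i=1}^t a_{\max(u_i,1)}-(t-1)\ \geq\ a_{w+1}+(t-1)(\Delta-1)\ \geq\ a_{w+1}+\Delta-1 .
\]
Since $T$ commutes with $\Om$, the claimed estimate holds for every layer of the tower.
Since $T$ preserves fiber sequences and $r>\ell w+1$ for large $\Delta$, it holds for every stage.
By convergence, it holds for $Y'$.

\smallskip
\emph{Step 3: Adding the next cubes.}
Let $G'$ be the $p$-localization of the pushout
\[
Y'\cup_{Q'\times K_{w-1}}(Q'\times K_w),
\]
and put $G=G'|_\cJ$.
There is a natural map $\Si_+G'\to E_w(J')$ over $\Sph$.
The inclusion $Y'\to G'$ is $a_w$-connected, with cofiber $Q'_+\wedge B_w$.
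Note that $a_w+r=a_{w+1}+\Delta$.
So (C1) and Step~2 show that
\begin{equation}\label{eq:fiber}
Y_0\longrightarrow\fib\big(TG'\to\Om(T\Si_+Q'\wedge B_w)\big)
\end{equation}
is $(a_{w+1}+\Delta-c)$-connected.

Using the section $\tau$, we form the pullback
\[
F=TG'\times_{\Om(T\Si_+Q'\wedge B_w)}\Om(\Gamma^wJ\wedge B_w).
\]
Since $\tau$ is a section under $\Si_+Q$, the map $G\to TG'$ lifts to $F$.
The fiber of $F\to\Om(\Gamma^wJ\wedge B_w)$ is the target of~\eqref{eq:fiber}, and the base is $a_w$-connected.
Hence $F$ is simply connected.
By (C2), the map $\Si(F/Y_0)\to\Gamma^wJ\wedge B_w$ is $(a_{w+1}+\Delta-c)$-connected.
Dividing both sides by $\Si(G/Y_0)=\Si_+Q\wedge B_w$, we get a map of the same connectivity
\[
\Si(F/G)\longrightarrow(\Gamma^wJ/\Si_+Q)\wedge B_w .
\]
The target has finitely many cells, in dimensions between $a_w+1$ and $a_{w+1}+c$.
If $\Delta$ is large enough, Lemma~\ref{lem:cells} applies.
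It gives a factorization $G\to Y\to F$ for which $\Si(Y/Y_0)\to\Gamma^wJ\wedge B_w$ is an equivalence.

\smallskip
\emph{Step 4: The stable type of $Y$.}
Consider the composite over $\Sph$
\[
\Si_+Y\longrightarrow\Si_+TG'\longrightarrow T\Si_+G'\longrightarrow TE_w(J')\simeq E_w(J).
\]
On $\Si_+G$ it is the natural map.
In particular it identifies $\Si_+Y_0$ with $E_{w-1}(J)$, and it has the required form on $K_0$ and on $Q\times K_w$.
On the quotient $\Si(Y/Y_0)$, it is the equivalence of Step~3 followed by $\tau\wedge B_w$ and then by~\eqref{eq:tau} smashed with $B_w$.
As $\tau$ is a section of~\eqref{eq:tau}, this is an equivalence.
Hence $\Si_+Y\simeq E_w(J)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first treat a universal example.
Fix a prime $p$ and an integer $s$ with $1\leq s<p$.
Let $J$ be a finite, $1$-connective, $p$-torsion spectrum with a map to $\Sph$.
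Each $\Gamma^uJ$ with $1\leq u\leq s$ is again finite, $1$-connective and $p$-torsion.
For large $n$, let $V$ be the $n$-connected finite complex with $\Si V\simeq\Sigma^n\Gamma^sJ$.

\begin{prop}\label{prop:universal}
There is a number $\Delta$, depending only on $p$, $s$ and $J$, such that the following holds for all sufficiently large $n$ and $r=\lceil n/(s+1)\rceil+\Delta$.
There is a map $V\to R(S^n)$ whose composite with the evaluation map is stably the $n$-th suspension of $\Gamma^sJ\to\Sph$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:desuspend} with $w=s$, with $\cJ$ a point, and with $Q=\varnothing$.
For large $n$ we have $2\Delta\leq r\leq n$.
Moreover $a_{s+1}\geq n+1$, so that $K_s=K$ for every object of $\cC$.
We obtain a $p$-local system $Y$ under $K_0$ whose relative suspension spectrum is $B=E_s(J)/E_0$.

Since $B$ is $p$-torsion, $K_0\to Y$ is a rational equivalence.
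Let $F$ be the pullback of $Y\to Y_{\mathbb Q}\leftarrow K_0[1/p]$.
This is a system of simply connected spaces under $K_0$ with $F_{(p)}\simeq Y$ and $F[1/p]\simeq K_0[1/p]$.
Therefore $\Si(F/K_0)\simeq B$ holds integrally.

Choose finite CW models with $\Gamma^sJ\subset\dots\subset\Gamma^1J$ and with all cells in positive dimensions.
Then $B$ is the subcomplex of $\Gamma^1J\wedge(K/K_0)$ with cells $e\wedge x$.
Here $x$ is an $a$-cube with $a_u<a\leq a_{u+1}$, and $e$ is a cell of $\Gamma^uJ$.
Such a cell has type $a$ and dimension greater than $a$, and $\sigma$ acts by subdividing $x$.

By Lemma~\ref{lem:cells}, there is a system $W$ obtained from $K_0$ by attaching corresponding cells, with $\Si(W/K_0)\simeq B$.
After cellular approximation, the chain map of $\sigma$ on $W$ is naturally chain homotopic to the one on $B$.
The groups of cellular chains are the relative homotopy groups of consecutive skeleta.
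So this chain homotopy is realized by a natural homotopy of $\sigma$, and we may assume that the two chain maps agree.
Then $W$ is thin, and Proposition~\ref{prop:thin} provides $\rho\colon W\to R$.

Now take $K=\square^{n+1}$.
Let $W(\partial K)\subset W(K)$ be the union of the values of $W$ on the proper faces.
By naturality, $\rho$ maps it to $R(\partial K)$.
The quotient $W(K)/W(\partial K)$ is stably $\Sigma^{n+1}\Gamma^uJ$, where $u\leq s$ is determined by $a_u<n+1\leq a_{u+1}$.

Since cubes are contractible, the natural transformation $W\to R\to K$ is the unique one.
The equivalence in Proposition~\ref{prop:desuspend} is over $\Sph\simeq\Si_+K$.
It follows that
\[
W(K)/W(\partial K)\longrightarrow K/\partial K=S^{n+1}
\]
is stably the suspension of $\Gamma^uJ\to\Sph$.
It suffices to check this at $p$, because the source is $p$-torsion.

The space $W(\partial K)$ is $(r-1)$-connected, and its inclusion into $W(K)$ is $(n+1)$-connected.
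The dimension of $V$ exceeds $n$ by a constant.
So for large $n$, (C1) realizes the stable map $\Sigma^{n+1}\Gamma^sJ\to\Sigma^{n+1}\Gamma^uJ$ by a map of pairs
\[
(CV,V)\longrightarrow(W(K),W(\partial K)).
\]
The composite $V\to W(\partial K)\to R(\partial K)$ has the required stable class.
Finally, $\partial K$ is bi-Lipschitz homeomorphic to $S^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $s\leq k$.
Lift $x$ to $\Sigma^n\II^{\wedge s}$ and decompose the lift into its primary components.
Those at primes $p\leq s$ can be discarded, since the order of $x$ is prime to $s!$.
Those at primes with $2p-3>k$ vanish.

For each remaining prime $p$, choose a finite, $1$-connective, $p$-torsion spectrum $J_p$ with a $(k+1)$-connected map to $\II_{(p)}$.
A stage of a homology decomposition will do.
The $p$-component of the lift then lifts further to $\Sigma^nJ_p^{\wedge s}$.
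Averaging over $\Sigma_s$ gives a map $J_p^{\wedge s}\to\Gamma^sJ_p$ over $\Sph$.
Hence $x$ factors stably through $\bigvee_p\Sigma^n\Gamma^sJ_p$.

Let $V_p$ be the corresponding $n$-connected complexes.
Since $\dim X\leq2n$, the stable lift is realized by a map $X\to\bigvee_pV_p$.
Only finitely many triples $(p,s,J_p)$ occur for a given $k$.
So for $n$ large in terms of $k$, Proposition~\ref{prop:universal} gives a map $\bigvee_pV_p\to R(S^n)$ with $r\leq n/(s+1)+C(k)$.
The composite $X\to R(S^n)$ is represented by a Lipschitz map of rank at most $r$ in the class $x$.
The finitely many remaining values of $n$ are covered by enlarging $C$, because $\rk(x)\leq n$.

If $x\notin F^{s+1}$, then $(s+1)(\rk(x)+1)>n$ by Theorem~\ref{thm:lower}.
This gives the lower bound.
\end{proof}

\section{The prime two}\label{sec:two}

The factors in~\eqref{eq:product} can be exchanged by rotating the coordinates.
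At the prime two, this symmetry gives a further obstruction.
Let $C_2$ act on $\II\wedge\II$ by swapping the factors, on $S^N$ antipodally, and on $\Sph$ trivially.

\begin{lemma}\label{lem:equivariant}
Let $N\geq1$, and suppose that $\rk(x)+N\leq n/2-2^N$.
Then the composite $\Si_+(X\times S^N)\to\Si_+X\xrightarrow{x}\Sigma^n\Sph$ lifts equivariantly to $\Sigma^n\II\wedge\II$.
\end{lemma}

\begin{proof}
Write $n=2m+n'$, where $2^N$ divides $m$ and $0\leq n'<2^{N+1}$.
Clifford multiplication gives a smooth map $c\colon S^N\to\mathrm O(m)$ with $c(-v)=-c(v)$.
Define isometries of $\RR^m\times\RR^m\times\RR^{n'}$, and hence of $S^n$, by
\[
\lambda_v(y,z,t)=\Big(\frac{y+c(v)z}{\sqrt2},\ \frac{y-c(v)z}{\sqrt2},\ t\Big).
\]
Replacing $v$ by $-v$ swaps the first two components.

Let $f$ be a representative of $x$ of least rank.
Then $(\xi,v)\mapsto\lambda_vf(\xi)$ is an equivariant map $X\times S^N\to S^m\wedge S^m\wedge S^{n'}$ of rank at most $\rk(x)+N<m$.
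We factor it as in~\eqref{eq:product}, using an equivariant triangulation.
The involution exchanges $(A_1,g_1)$ with $(A_2,g_2)$ and preserves $(A_3,g_3)$.
As in Section~\ref{sec:lower}, the map $g_1$ lifts to $\Sigma^m\II$, and we use the corresponding lift for $g_2$.
The product is an equivariant lift to $(\II\wedge\II)\wedge S^m\wedge S^m\wedge S^{n'}$.
Composing with $\lambda_v^{-1}$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:etasq}]
The upper bound is Theorem~\ref{thm:main} with $s=1$.
By Lemma~\ref{lem:equivariant}, it remains to find one $N$ for which the constant map $\eta^2$ is not in the image of
\[
\pi_2\operatorname{Map}^{C_2}(S^N_+,\II\wedge\II)\longrightarrow\pi_2\operatorname{Map}^{C_2}(S^N_+,\Sph).
\]
These mapping spectra have finite homotopy groups in positive degrees.
If a lift existed for every $N$, then by compactness $\eta^2$ would lie in the image of $\pi_2(\II\wedge\II)^{hC_2}\to\pi_2\Sph^{hC_2}$.
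We show that it does not, working $2$-adically.

By Lin's theorem~\cite{Lin}, we have $\Sph^{hC_2}\simeq\Sph\vee\Si_+\RP^\infty$, and the constant class is $(\eta^2,0)$.
By its extension in~\cite{LNR}, the Tate diagonal identifies the Tate spectrum of $\II\wedge\II$ with $\II$.
So there is a cofiber sequence
\[
(\II\wedge\II)_{hC_2}\longrightarrow(\II\wedge\II)^{hC_2}\longrightarrow\II,
\]
compatible with the splitting of $\Sph^{hC_2}$.

Let $\theta\in\pi_1(\II\wedge\II)^{hC_2}$ be the diagonal $S^1\to S^1\wedge S^1$ followed by $\eta\wedge\eta$.
It maps to $\eta\in\pi_1\II$.
Hence $\pi_2(\II\wedge\II)^{hC_2}$ is generated by $\eta\theta$ and the norm of $\eta\wedge\eta$.
The image of the second generator in $\pi_2\Sph^{hC_2}$ has first component zero and is supported on the base point of $\RP^\infty$.

The image of $\theta$ has the form $(\eta,y)$.
Its underlying non-equivariant class is zero, so the transfer of $y$ is $\eta$.
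On the base point the transfer is multiplication by $2$, so $y$ has a non-zero component in $\pi_1\Si\RP^\infty=\ZZ_2$.
Multiplication by $\eta$ maps this group isomorphically to $\pi_2\Si\RP^\infty$.
Thus every element of the image with first component $\eta^2$ has a non-zero component in $\pi_2\Si\RP^\infty$.
In particular, $(\eta^2,0)$ is not in the image.
\end{proof}

\section{Applications}\label{sec:app}

In co-degree one, $F^2=0$.
Jung and Rot~\cite{JR} show that for connected $X$, the group $F^1$ is zero if $X$ is of type~I and $\ZZ_2$ if $X$ is of type~II.
For $n\geq4$, type~II means that every embedded closed surface with orientable normal bundle has trivial normal bundle.
Theorems~\ref{thm:lower} and~\ref{thm:main} turn this dichotomy into a statement about the rank.

\begin{corollary}
Let $X$ be a closed connected $(n+1)$-manifold with $n$ sufficiently large.
If $X$ is of type~I, then every Lipschitz map $X\to S^n$ of rank less than $n$ is null-homotopic.
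If $X$ is of type~II, then exactly one non-trivial homotopy class contains such a map, and its least rank is $n/2+O(1)$.
\end{corollary}

\begin{example}
Let $X=S^{n+k}$.
Table~\ref{tab} lists the limit of $\rk(x)/n$ for some classical stable classes $x$, where $p$ is an odd prime.
For their Adams filtrations see~\cite{Ra}.
The classes $\alpha_t$ show that every number $1/w$ with $w\geq2$ occurs as such a limit.
\begin{table}[ht]
\centering
\begin{tabular}{r|c|c|c|c}
class & $\eta,\ \nu,\ \sigma$ & $\eta^2$ & $\alpha_t\ \ (1\leq t<p)$ & $\beta_1$\\
\hline
co-degree $k$ & $1,\ 3,\ 7$ & $2$ & $2t(p-1)-1$ & $2p(p-1)-2$\\
filtration & $1$ & $2$ & $t$ & $2$\\
$\lim\rk(x)/n$ & $1/2$ & $1/2$ & $1/(t+1)$ & $1/3$
\end{tabular}
\medskip
\caption{The asymptotic rank of some stable homotopy classes.}\label{tab}
\end{table}
\end{example}

Finally, recall that the $j$-dilation of a map is the supremum of the norm of $\Lambda^jDf$.
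It vanishes exactly when the rank is less than $j$.
Wenger and Young~\cite{WY} asked whether Guth's maps of small dilation can be modified to maps of small rank.
In general they cannot.

\begin{corollary}
Let $p\geq5$ and $m=n+2p-3$, and suppose that
\[
\frac{3m}{2p}<j\leq\Big\lfloor\frac n2\Big\rfloor .
\]
Then $\alpha_1\in\pi_m(S^n)$ contains maps of arbitrarily small $j$-dilation, but no Lipschitz map of rank less than $j$.
Such integers $j$ exist for all large $n$.
\end{corollary}

\begin{proof}
Guth~\cite[\S3]{Gu} shows that for $m_0>n_0$, the $(m-m_0)$-fold suspension of a class in $\pi_{m_0}(S^{n_0})$ contains maps of arbitrarily small $j$-dilation whenever $j>mn_0/m_0$.
The class $\alpha_1$ is suspended from $\pi_{2p}(S^3)$, which gives the first claim.
It is stably detected by the reduced power $P^1$, so its stable class does not lie in $F^2$.
The proof of Theorem~\ref{thm:lower} then rules out any representative of rank less than $\lfloor n/2\rfloor$.
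\end{proof}

\end{document}
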